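\documentclass[11pt,leqno]{article}
\usepackage{amssymb,amsmath,amsthm,mathrsfs}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}
\allowdisplaybreaks
\def\rr{{\mathbb R}}
\def\rn{{\rr^n}}
\def\cn{{\mathbb N}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{quest}[thm]{Question}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\title{\bf P\'olya's conjecture without loss on flattened Lipschitz domains
and an anisotropic estimate for the remainder of Weyl's law}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
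Let $\Omega\subset\rn$, $n\ge2$, be a bounded open set lying in a horizontal slab of height $w$.
Suppose that for every $r>0$ its horizontal $r$-neighborhood has volume at most $(1+r/\ell)^n|\Omega|$.
We prove that all Dirichlet eigenvalues satisfy
$$k\le \frac{|\Omega|\omega(n)}{(2\pi)^n}\left[\lambda_k(\Omega)^{n/2}
+\Big(\frac{C_n}{\ell}-\frac{c_n}{w}\Big)\lambda_k(\Omega)^{\frac{n-1}{2}}\right],$$
where $C_n,c_n>0$ depend only on $n$. Hence every bounded Lipschitz domain, whatever its topology,
satisfies P\'olya's conjecture for all $k$ once it is compressed enough in one direction.
For $n\ge3$ the same holds for its image under any linear map whose second largest singular value
is large enough compared with the smallest one. On these domains both the loss and the threshold
disappear from the $\epsilon$-loss theorem of Jiang and Lin.
\end{abstract}

\tableofcontents

\section{Introduction}
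\subsection{Weyl's law and P\'olya's conjecture}
Let $0<\lambda_1(\Omega)\le\lambda_2(\Omega)\le\cdots$ denote the Dirichlet eigenvalues of the Laplacian on a
bounded open set $\Omega\subset\rn$, $n\ge2$. Write $\omega(n)$ for the volume of the unit ball and set
$L_n=\omega(n)/(2\pi)^n$. Weyl's law says that $k\sim L_n|\Omega|\lambda_k^{n/2}$, and P\'olya's conjecture
\cite{Polya54} is the inequality
\begin{equation}\label{polya}
k\le L_n|\Omega|\lambda_k(\Omega)^{n/2},\qquad k\in\cn.
\end{equation}
Berezin \cite{Berezin} and Li--Yau \cite{LY} proved it with the extra factor $(1+2/n)^{n/2}<e$.
In the plane, Speciel \cite{Speciel} has lowered this factor to $3/2$.

P\'olya \cite{Polya61} proved \eqref{polya} for tiling domains. Laptev \cite{Laptev} proved it for products in which
a factor of dimension at least two satisfies it, and Filonov, Levitin, Polterovich and Sher
\cite{FLPS23,FLPS25} for balls and planar annuli. Recently Tang and Wang \cite{TW} proved it for all bounded simply connected
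planar domains, and Baur \cite{Baur} turned their argument into an exact formula for the remainder.
Some thin domains are also covered: see Freitas--Salavessa \cite{FS} for families obtained by subdividing a larger
domain, and He--Wang \cite{HW} for thin products.

For a general bounded Lipschitz domain, Jiang and Lin \cite{JL} showed that $k-L_n|\Omega|\lambda_k^{n/2}$ is at most
\begin{equation}\label{JL}
L_n\lambda_k^{\frac{n-1}2}\left[C_{Lip}(\Omega)|\partial(\mathscr R\setminus\overline\Omega)|
\Big(\frac\pi2+5n^2\pi\log_2\frac{10\,\mathrm{width}(\Omega)\sqrt{\lambda_k}}{\pi}\Big)-c(n)|\mathscr R_{n-1}|\right].
\end{equation}
Here $\mathscr R$ is a circumscribed box with base $\mathscr R_{n-1}$, the constant $c(n)>0$ is explicit, and
\begin{equation}\label{clip}
|\{z\in\rn:\dist(z,\partial\Omega)\le r\}|\le C_{Lip}(\Omega)|\partial\Omega|\,r,\qquad 0<r<\mathrm{width}(\Omega).
\end{equation}
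See \cite{NS} for an earlier uniform estimate of the same order. Jiang and Lin deduced that \eqref{polya} holds up to a factor
$1+\epsilon$ for all $\lambda_k$ above an explicit threshold $\Lambda(\epsilon,\Omega)$.

The negative term in \eqref{JL} cannot absorb the positive one for all $k$. The positive term grows with $\lambda_k$,
and it does not become small when $\Omega$ is flat.

\begin{quest}\label{question}
Is there a remainder estimate on general Lipschitz domains in which the negative term can dominate at every energy,
so that one may take $\epsilon=0$ and $\Lambda=0$?
\end{quest}

\subsection{An anisotropic remainder estimate}
We call the $n$-th direction vertical. Let $B_r$ be the open ball of radius $r$ about the origin, and let
$B_r'=B_r\cap(\rr^{n-1}\times\{0\})$.

\begin{defn}\label{defn-scale}
A number $\ell>0$ is a {\em horizontal scale} for a bounded open set $\Omega$ if
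\begin{equation}\label{scale}
|\Omega+B_r'|\le (1+r/\ell)^n|\Omega|\qquad\text{for all } r>0.
\end{equation}
\end{defn}

Horizontal pieces of the boundary do not contribute to \eqref{scale}, and the condition is unchanged when $\Omega$
is compressed vertically. Our first result answers Question \ref{question}.

\begin{thm}\label{main}
For each $n\ge2$ there are $C_n,c_n>0$ with the following property. Let $\Omega\subset\rr^{n-1}\times(0,w)$ be a bounded open set
with horizontal scale $\ell$. Then for all $k\in\cn$,
\begin{equation}\label{main-ineq}
k\le L_n|\Omega|\lambda_k(\Omega)^{n/2}+\Big(\frac{C_n}{\ell}-\frac{c_n}{w}\Big)L_n|\Omega|\lambda_k(\Omega)^{\frac{n-1}{2}}.
\end{equation}
In particular, P\'olya's conjecture holds on $\Omega$ if $\ell\ge K_nw$, where $K_n=2C_n/c_n$.
\end{thm}

Flat boxes show that the negative term has the best possible order in $w$ and in $\lambda_k$.
For a bounded Lipschitz domain we put
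$$\ell_0(\Omega)=\frac{|\Omega|}{C_{Lip}(\Omega)|\partial\Omega|}.$$
We shall see that this is a horizontal scale for every choice of the vertical direction. So, with no flatness assumption,
Theorem \ref{main} gives the $\epsilon$-loss inequality for $\lambda_k\ge (C_n/(\epsilon\,\ell_0))^{2}$.
This threshold involves neither a logarithm nor the box $\mathscr R$.

\subsection{P\'olya's conjecture on linear images and concrete examples}
For an invertible matrix $A$, let $s_1(A)\ge\cdots\ge s_n(A)>0$ be its singular values.

\begin{cor}\label{cor-flat}
Let $\Omega\subset\rn$ be a bounded Lipschitz domain, $n\ge2$. P\'olya's conjecture holds for all Dirichlet eigenvalues of $A\Omega$ whenever
$$\frac{s_{n-1}(A)}{s_n(A)}\ge K_n\frac{C_{Lip}(\Omega)|\partial\Omega|\diam(\Omega)}{|\Omega|}.$$
\end{cor}

For a planar Lipschitz domain with any number of holes, this leaves out only a family of linear images that is compact modulo similarities.
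In higher dimensions two long directions are enough.

\begin{thm}\label{thm-affine}
Let $\Omega\subset\rn$ be a bounded Lipschitz domain, $n\ge3$. There is $K(\Omega)<\infty$ such that P\'olya's conjecture holds
for all Dirichlet eigenvalues of $A\Omega$ whenever $s_2(A)\ge K(\Omega)s_n(A)$.
\end{thm}

\begin{rem}
Theorem \ref{main} also applies to sets that are not Lipschitz. Let $\Omega\subset\rr^{n-1}\times(0,w)$ be bounded and open.

(i) If $\Omega$ is star-shaped with respect to every point of a horizontal $(n-1)$-ball of radius $\ell$, then $\Omega+B_r'$ lies in a
translate of $(1+r/\ell)\Omega$. So \eqref{polya} holds if $\ell\ge K_nw$.

(ii) If $n=2$ and each horizontal line meets $\Omega$ in at most $N$ intervals, then $|\Omega+B'_r|\le|\Omega|+2Nrw$.
So \eqref{polya} holds if $|\Omega|\ge K_2Nw^2$.
\end{rem}

\begin{rem}
We do not prove P\'olya's conjecture for all domains. Theorem \ref{thm-affine} omits maps of bounded distortion, and also maps
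with a single long direction. Applied to cylinders over a set $\Sigma\subset\rr^{n-1}$, the second case would give Berezin's inequality for
Riesz means of order $1/2$ on $\Sigma$, which we do not know how to prove in general.
The constants $C_n,c_n$ can be computed from the proof, but we have not done so. The constant $K(\Omega)$ comes from a compactness argument.
\end{rem}

\subsection{Our method and plan of the paper}
We treat the vertical variable as time. The Dirichlet form is compared with a first order system whose generator at time $x$ is built
from the indicator function of the section at height $x$ and one fixed Fourier multiplier. The integrated trace of the generator
gives exactly the Weyl term. Two corrections appear. The first is a loss, because the multiplier does not preserve supports. We bound it by the volume of
horizontal boundary layers. The second is a gain, given by the distance in trace norm from the monodromy of the system to the identity.
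We bound it from below using the fact that oblique waves drift horizontally while they cross the domain.

Counting by eigenphases goes back to the oscillation theory of Pr\"ufer and Morse, and Lemma \ref{lem-index} is close to Krein's results on
dissipative Volterra operators \cite{GK}. The idea of proving \eqref{polya} by a positive unitary evolution whose total phase is the Weyl term is due to Tang
and Wang \cite{TW}. The role of the leftover phases was made exact by Baur \cite{Baur}. Their evolution follows the boundary of a simply connected planar
domain and differs from ours. The slowly varying case of Theorem \ref{thm-affine} follows Laptev's product argument \cite{Laptev}.

Section 2 contains the eigenvalue count. In Section 3 we estimate the loss and the gain, and prove Theorem \ref{main} and
Corollary \ref{cor-flat}. In Section 4 we show that almost flat pieces of boundary cause almost no loss, and prove Theorem \ref{thm-affine}.

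Throughout, $m=n-1$ and points of $\rn$ are written $(y,x)\in\rr^m\times\rr$. We denote by $\Omega_x$ the section at height $x$, by $\chi_x$ its
indicator function, and by $d_x(y)=\dist(y,\Omega_x)\in[0,\infty]$ the distance to it. A function of the frequency $\eta\in\rr^m$ is identified with the corresponding
Fourier multiplier on $L^2(\rr^m)$. We use
$$p=1-|\eta|^2,\qquad \kappa=p_+^{1/2},\qquad \mu=(-p)_+^{1/2},\qquad g=\kappa^{1/2},$$
so that $p=g^4-\mu^2$ is the operator $1+\Delta_y$. Inner products are conjugate linear in the first entry.
We write $\|\cdot\|$ for Hilbert space and operator norms, $\|\cdot\|_1$ for the trace norm and $\|\cdot\|_2$ for the Hilbert--Schmidt norm.
For multipliers $a,b$ and a function $f(y)$,
\begin{equation}\label{schatten}
\|fa\|_2=(2\pi)^{-m/2}\|f\|_{L^2}\|a\|_{L^2},\qquad \|afb\|_1\le\|a\|_{L^2}\|f\|_{L^1}\|b\|_{L^2}.
\end{equation}
Constants $C,c>0$ depend only on $n$ and on the parameters shown as subscripts.

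\section{An eigenvalue count by eigenphases}
Let $H(t)$, $0<t<2w$, be self-adjoint and integrable in trace norm. The {\em evolution generated by $H$} is the solution of $U'=iHU$, $U(0)=I$.
It is unitary, and $U(t)-I$ is of trace class. If $\tilde U$ is generated by $\tilde H$ and $\rho$ is bounded, Duhamel's formula gives
\begin{equation}\label{duhamel}
\|U(t)-\tilde U(t)\|_1\le\int_0^{2w}\|H-\tilde H\|_1,\qquad \|[\rho,U(t)]\|_1\le\int_0^{2w}\|[\rho,H]\|_1.
\end{equation}
Operator functions given on $(0,w)$ are always extended to $(0,2w)$ so as to be symmetric about $w$.

\begin{lem}\label{lem-index}
Let $\mathcal H_0,\mathcal H$ be separable Hilbert spaces, and let $a(x):\mathcal H_0\to\mathcal H$, $0<x<w$, be square integrable in
Hilbert--Schmidt norm. Let $F\subset L^2((0,w);\mathcal H_0)$ be a subspace of dimension $k$. Suppose that for each $\phi\in F\setminus\{0\}$
the path $z(x)=\int_0^xa\phi$ satisfies
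$$z(w)=0,\qquad \int_0^w\|\phi\|^2<\int_0^w\|a^*z\|^2.$$
If $U$ is generated by $aa^*$, then
$$2\pi k\le 2\int_0^w\|a\|_2^2-\|U(2w)-I\|_1.$$
\end{lem}

\begin{proof}
For $\psi\in L^2((0,2w);\mathcal H_0)$ put $c_\psi(t)=\int_0^ta\psi$, and define
$$\mathcal M(\psi_1,\psi_2)=\int_0^{2w}\langle\psi_1,\psi_2\rangle+i\langle c_{\psi_1},c_{\psi_2}'\rangle.$$
Note that $\im\mathcal M(\psi,\psi)=\frac12\|c_\psi(2w)\|^2$.

{\bf Step 1. Two families of test functions.}
Given $\phi\in F$, let $\tilde z(x)=\int_0^xaa^*z$, and for $0<x<w$ set
$$\psi(x)=(\phi+ia^*z)(x),\qquad \psi(2w-x)=(\phi-ia^*z)(x).$$
Then $c_\psi(x)=(z+i\tilde z)(x)$ and $c_\psi(2w-x)=(-z+i\tilde z)(x)$. In particular $c_\psi(2w)=0$. Moreover
$$\int_0^{2w}\im\langle c_\psi,c_\psi'\rangle=2\re\int_0^w\big(\langle z,\tilde z'\rangle-\langle\tilde z,z'\rangle\big)=4\int_0^w\|a^*z\|^2.$$
Hence $\mathcal M(\psi,\psi)=2\int_0^w(\|\phi\|^2-\|a^*z\|^2)$, and $\mathcal M$ is Hermitian and negative definite on this copy of $F$.

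Next take finitely many orthonormal eigenvectors $\xi_1,\dots,\xi_J$ of $U(2w)$, with eigenvalues $e^{i\theta_j}$, $0<\theta_j<2\pi$.
Put $\psi_j=ia^*U\xi_j$, so that $c_{\psi_j}=(U-I)\xi_j$. For every $\psi$,
$$\mathcal M(\psi_j,\psi)=\int_0^{2w}-i\langle U\xi_j,c_\psi'\rangle+i\langle(U-I)\xi_j,c_\psi'\rangle=-i\langle\xi_j,c_\psi(2w)\rangle.$$
The two families define a linear map from $F\oplus\mathbb C^J$ to $L^2((0,2w);\mathcal H_0)$. The matrix of the pull-back of $\mathcal M$ is block triangular.
It has $k$ negative eigenvalues, and its other eigenvalues are
\begin{equation}\label{eig}
-i(e^{i\theta_j}-1)=2\sin(\theta_j/2)\,e^{i\theta_j/2},\qquad 1\le j\le J.
\end{equation}

{\bf Step 2. The argument of a determinant.}
Let $\Psi(t)$ and $P(t)$ be the linear maps on $F\oplus\mathbb C^J$ that give $\psi(t)$ and $c_\psi(t)$. Thus $P'=a\Psi$. For $\varepsilon>0$ set
$$M(t)=(\varepsilon+i\varepsilon^2)I+\int_0^t(\Psi^*\Psi+iP^*a\Psi).$$
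Then $\im M=\varepsilon^2I+\frac12P^*P>0$, so the eigenvalues of $M(t)$ have arguments in $(0,\pi)$. The sum $\Theta(t)$ of these arguments is a continuous branch of
$\arg\det M(t)$. With $Y=(M^*)^{-1}\Psi^*$ we have, almost everywhere,
\begin{align*}
\Theta'=\im\tr(M^{-1}M')&=\im\tr(Y^*M^*Y)+\re\tr\big((PY)^*a\big)\\
&\le-\tfrac12\|PY\|_2^2+\|PY\|_2\|a\|_2\le\tfrac12\|a\|_2^2.
\end{align*}
As $\varepsilon\to0$ we have $\Theta(0)\to0$, and $\Theta(2w)\to\pi k+\frac12\sum_j\theta_j$ by Step 1. Therefore
$$2\pi k+\sum_{j=1}^J|e^{i\theta_j}-1|\le2\pi k+\sum_{j=1}^J\theta_j\le2\int_0^w\|a\|_2^2.$$
Since $U(2w)-I$ is compact and normal, the supremum of the first sum is $\|U(2w)-I\|_1$.
\end{proof}

For a bounded open set $\Omega\subset\rr^m\times(0,w)$, let $U_\Omega$ be the evolution on $L^2(\rr^m)$ generated by $g\chi_xg$.
To compare it with the Dirichlet problem we must control the part of $\kappa v$ that falls outside $\Omega_x$ when $v$ is supported inside.

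\begin{defn}\label{defn-leak}
Fix a horizontal scale $\ell$ for $\Omega$. A pair $(\alpha,\tau)$ is a {\em leakage bound} if there is a measurable family of
Hilbert--Schmidt operators $R_x$ on $L^2(\rr^m)$ such that $\int\|R_x\|_2^2\,dx\le\alpha^2|\Omega|/\ell$ and
$$\|(1-\chi_x)\kappa v-R_xgv\|\le\tau\|\mu v\|+\alpha\ell^{-1/2}\|v\|\qquad\text{for all $x$ and all }v\in C_c^\infty(\Omega_x).$$
\end{defn}

By the triangle inequality, a convex combination of leakage bounds is a leakage bound.

\begin{prop}\label{prop-count}
Let $(\alpha,\tau)$ be a leakage bound with $\tau<1$, and let $\delta\ge 2\alpha^2/((1-\tau^2)\ell)$. If $\lambda_k(\Omega)<1-\delta$, then
$$k\le (L_n+\delta)|\Omega|-\frac1{2\pi}\|U_\Omega(2w)-I\|_1.$$
\end{prop}

\begin{proof}
Let $\tilde R_x=(2/(1-\tau^2))^{1/2}R_x$, so that $\int\|\tilde R_x\|_2^2\,dx\le\delta|\Omega|$. For $v\in C_c^\infty(\Omega_x)$, the Cauchy--Schwarz inequality gives
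$$\|(1-\chi_x)\kappa v\|^2\le\|\mu v\|^2+\|\tilde R_xgv\|^2+\delta\|v\|^2.$$
Define $a(x):L^2\oplus L^2\to L^2$ by $a(x)(f_1,f_2)=g\chi_xf_1+\tilde R_x^*f_2$. Then
\begin{equation}\label{section}
\|a(x)^*gv\|^2=\|\chi_x\kappa v\|^2+\|\tilde R_xgv\|^2\ge\|\kappa v\|^2-\|\mu v\|^2-\delta\|v\|^2=(1-\delta)\|v\|^2-\|\nabla_yv\|^2.
\end{equation}
By the min-max principle there is a $k$-dimensional subspace of $C_c^\infty(\Omega)$ whose nonzero elements satisfy $\int|\nabla u|^2<(1-\delta)\int|u|^2$.
To such a $u$ assign $\phi=(\partial_xu,0)$. This map is injective, and the corresponding path is $z(x)=gu(\cdot,x)$.
By \eqref{section} the hypotheses of Lemma \ref{lem-index} hold.

Since $\int\kappa\,d\eta=\omega(n)/2$, we have $\|g\chi_x\|_2^2=\pi L_n|\Omega_x|$, and so $\int_0^w\|a\|_2^2\le(\pi L_n+\delta)|\Omega|$.
By \eqref{duhamel}, the evolution generated by $aa^*$ differs from $U_\Omega$ by at most $2\delta|\Omega|$ in trace norm. Hence
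$$2\pi k\le(2\pi L_n+4\delta)|\Omega|-\|U_\Omega(2w)-I\|_1.\qedhere$$
\end{proof}

\section{Quantitative remainder estimate}
Let $\ell$ be a horizontal scale for $\Omega$. We shall use two consequences of \eqref{scale}:
\begin{align}
|\{(y,x)\notin\Omega:d_x(y)<r\}|&\le n\,r\,(1+r/\ell)^{n-1}\,|\Omega|/\ell,\label{layer}\\
|\Omega\,\triangle\,(\Omega+h)|&\le2n|h|\,|\Omega|/\ell\qquad\text{for horizontal }h.\label{shift}
\end{align}
To obtain \eqref{shift}, divide $h$ into $N$ equal steps, apply \eqref{scale} to each, and let $N\to\infty$.

Fix $0\le\beta\in C_c^\infty((1/2,2))$ with $\sum_{j\in\mathbb Z}\beta(2^jt)=1$ for $t>0$, and put $g_j=g\,\beta(2^jp)$. Then
\begin{equation}\label{gj}
g=\sum_{j\ge0}g_j,\qquad \|g_j\|_{L^2}\le C2^{-3j/4},\qquad\|\nabla_\eta g_j\|_{L^2}\le C2^{j/4}.
\end{equation}

\subsection{The loss}
\begin{lem}\label{lem-loss}
Let $\ell\ge1$ and $0<\varepsilon<1$. There is a measurable family $R_x$ such that
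\begin{align}
\|(1-\chi_x)\kappa v-R_xgv\|&\le\varepsilon\|\mu v\|+\varepsilon\ell^{-1/2}\|v\|,\qquad v\in C_c^\infty(\Omega_x),\label{loss1}\\
\int\|1_{\{d_x\ge r\}}R_x\|_2^2\,dx&\le E(r)\,|\Omega|/\ell,\qquad r\ge0.\label{loss2}
\end{align}
Here $E$ is a bounded function that depends only on $n$ and $\varepsilon$, and $E(r)\to0$ as $r\to\infty$.
In particular, $(\alpha_n,1/2)$ is a leakage bound for some $\alpha_n\ge1$ depending only on $n$.
\end{lem}

\begin{proof}
Choose $J$ with $2^{-J}\le\varepsilon^2/\ell<2^{1-J}$, and let $\gamma_j=p^{-1/2}\beta(2^jp)$. Then
$$\kappa=\sum_{j=0}^J\gamma_j\,p+\kappa_*,\qquad 0\le\kappa_*\le2^{-J/2}\le\varepsilon\ell^{-1/2}.$$
We factor out $p$ because $pv=v+\Delta_yv$ is again supported in $\Omega_x$.

Take $\vartheta\in C_c^\infty(\{|y|<1\})$ equal to $1$ for $|y|\le1/2$. Let $b\ge1$, to be fixed below, and put
$r_{j,l}=b\,2^{j+j/(4n)+l}$ for $j,l\ge0$. Let $\gamma_{j,l}$ be the multiplier whose convolution kernel is that of $\gamma_j$ times $1-\vartheta(y/r_{j,l})$.
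The symbol $\gamma_j$ is supported in the unit ball, and its derivatives of order at most $M=16n^2$ are $O(2^{j(M+1)})$.
So its kernel and the gradient of its kernel are $O(2^{j(M+1)}|y|^{-M})$. Integrating over $|y|\ge r_{j,l}/2$ gives
\begin{equation}\label{tail}
(1+|\eta|)\,|\gamma_{j,l}(\eta)|\le C2^{j(M+1)}r_{j,l}^{\,m-M}\le Cb^{-1}2^{-2n(j+l)}.
\end{equation}

If $\Omega_x\ne\emptyset$, then for each $j$ its complement is the disjoint union of the sets
$$S_j=\{y\notin\Omega_x:d_x<r_{j,0}\},\qquad S_{j,l}=\{r_{j,l}\le d_x<2r_{j,l}\},\quad l\ge0.$$
On $S_j$ we write $\gamma_jpv=g_j\,gv$. On $S_{j,l}$, the support property of $pv$ gives
$$\gamma_jpv=\gamma_{j,l}\,pv=\gamma_{j,l}\,g^3\,gv-\gamma_{j,l}\,\mu\,\mu v.$$
Accordingly we define
$$R_x=\sum_{j=0}^J\Big(1_{S_j}g_j+\sum_{l\ge0}1_{S_{j,l}}\gamma_{j,l}\,g^3\Big).$$
By \eqref{tail} we can fix $b=b(n,\varepsilon)$ so that $\sum_{j,l}\sup|\gamma_{j,l}\,\mu|\le\varepsilon$. This proves \eqref{loss1}.

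For $j\le J$ we have $1+r_{j,0}/\ell\le C_\varepsilon2^{j/(4n)}$. So \eqref{layer} gives $\int|S_j|\,dx\le C_\varepsilon2^{5j/4}|\Omega|/\ell$.
Since $\ell\ge1$, it also gives $\int|S_{j,l}|\,dx\le Cr_{j,l}^n|\Omega|/\ell$. By \eqref{schatten}, \eqref{gj} and \eqref{tail},
$$\int\|1_{S_j}g_j\|_2^2\,dx\le C_\varepsilon2^{-j/4}\frac{|\Omega|}\ell,\qquad
\int\|1_{S_{j,l}}\gamma_{j,l}\,g^3\|_2^2\,dx\le C_\varepsilon2^{-2n(j+l)}\frac{|\Omega|}\ell.$$
The square roots of these coefficients are summable over all $j,l\ge0$. Each term of $R_x$ is annihilated by $1_{\{d_x\ge r\}}$ once $r$ exceeds
a number depending only on $j,l,n,\varepsilon$. The triangle inequality now gives \eqref{loss2}.
\end{proof}

\subsection{The gain}
The next lemma needs $\Omega$ to vary slowly in only one horizontal direction. This will matter in Section 4.

\begin{lem}\label{lem-gain}
Let $\Omega\subset\rr^m\times(0,w)$ with $w\ge1$. Suppose that $|\Omega\,\triangle\,(\Omega+he_1)|\le|h||\Omega|/\ell_1$ for all $h\in\rr$. Then
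$$\|U_\Omega(2w)-I\|_1\ge|\Omega|\Big(\frac cw-\frac{C}{w^{1/2}\ell}-\frac C{\ell_1}\Big).$$
\end{lem}

\begin{proof}
Write $U=U_\Omega$. Let $0<q\le1$, and let $Z$ be multiplication by $e^{iqy_1}$. For an operator $X$ write $X^q=Z^*XZ$.
This operation fixes functions of $y$ and replaces a multiplier $a(\eta)$ by $a(\eta+qe_1)$. Put
$$D=(g\chi_xg)^q-g\chi_xg,\qquad V=U^*U^q.$$
Then $V$ is generated by $U^*DU$, and
\begin{equation}\label{VU}
\|V(2w)-I\|_1\le2\|U(2w)-I\|_1.
\end{equation}

{\bf Step 1. Removing the singularity of $g$.}
Let $J\ge6$, $\varphi=\sum_{j<J}g_j$ and $D_0=(\varphi\chi_x\varphi)^q-\varphi\chi_x\varphi$. We claim that
\begin{equation}\label{DD0}
\int\|D-D_0\|_1\,dx\le C|\Omega|\big(q\,2^{-J/8}+q^{1/2}/\ell\big).
\end{equation}
Taking adjoints, it suffices to sum over the terms $g_i\chi_xg_j$ with $i\le j$ and $j\ge J$. By \eqref{schatten} and \eqref{gj},
\begin{equation}\label{gij}
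\|(g_ifg_j)^q-g_ifg_j\|_1\le C2^{-3(i+j)/4}\min\{1,q2^j\}\,\|f\|_{L^1}.
\end{equation}
For $j/2\le i\le j$ we take $f=\chi_x$. After integration in $x$ and summation in $i$, these terms contribute at most $Cq2^{-j/8}|\Omega|$.

For $i<j/2$, the supports of $g_i$ and $g_j$ are at least $2^{-i-3}$ apart. Let $\psi_i(y)=2^{-im}\psi(2^{-i}y)$, where $\psi$ is a fixed Schwartz function with integral $1$
and Fourier transform supported in $\{|\eta|<1/8\}$. Then $g_i(\chi_x*\psi_i)g_j=0$, so we may take $f=\chi_x-\chi_x*\psi_i$ in \eqref{gij}.
By \eqref{shift}, $\int\|f\|_{L^1}dx\le C2^i|\Omega|/\ell$. After summation in $i$, these terms contribute at most
$$C2^{-5j/8}\min\{1,q2^j\}\,|\Omega|/\ell\le Cq^{1/2}2^{-j/8}|\Omega|/\ell.$$
Summing over $j\ge J$ proves \eqref{DD0}.

{\bf Step 2. First order expansion.}
Since $\varphi$ is smooth, $\|D_0\|\le C_Jq$ and $\int\|D_0\|_1\,dx\le C_Jq|\Omega|$.
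The evolution $V_0$ generated by $U^*D_0U$ therefore satisfies $\|V_0(t)-I\|\le C_Jqw$. We insert this bound in the integral equation for $V_0$,
and compare $V$ with $V_0$ by \eqref{duhamel} and \eqref{DD0}. The result is
\begin{equation}\label{expand}
\Big\|V(2w)-I-i\int_0^{2w}U^*D_0U\Big\|_1\le|\Omega|\big(Cq2^{-J/8}+Cq^{1/2}/\ell+C_Jq^2w\big).
\end{equation}

{\bf Step 3. Testing against the momentum.}
Let $\rho$ be the multiplier $\eta_11_{\{|\eta|\le2\}}$, and let $T_h$ be translation by $he_1$. Then
$$[T_h,g\chi_xg]=g\,\big(\chi_x(\cdot-he_1)-\chi_x\big)\,T_hg.$$
Divide by $h$, apply \eqref{schatten} and let $h\to0$. This gives $\int\|[\rho,g\chi_xg]\|_1\,dx\le C|\Omega|/\ell_1$.
By \eqref{duhamel}, $\|U\rho U^*-\rho\|_1\le C|\Omega|/\ell_1$ at all times. Hence
$$\Big|\int_0^{2w}\tr(\rho\,U^*D_0U)-\int_0^{2w}\tr(\rho D_0)\Big|\le C_Jqw\,|\Omega|/\ell_1.$$
The second integral is explicit:
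$$\int_0^{2w}\tr(\rho D_0)=\frac{2|\Omega|}{(2\pi)^m}\int\eta_1\big(\varphi(\eta+qe_1)^2-\varphi(\eta)^2\big)\,d\eta
=-\frac{2q|\Omega|}{(2\pi)^m}\|\varphi\|_{L^2}^2.$$
Here $\|\varphi\|_{L^2}\ge\|g_0\|_{L^2}>0$. Since $\|\rho\|\le2$, we conclude from \eqref{VU} and \eqref{expand} that
$$\|U(2w)-I\|_1\ge|\Omega|\big(c_0q-Cq2^{-J/8}-C_Jq^2w-Cq^{1/2}/\ell-C_Jqw/\ell_1\big),$$
where $c_0>0$ does not depend on $J$. Fix $J$ with $C2^{-J/8}\le c_0/4$. Then take $q=c_1/w$, where $0<c_1\le1$ and $C_Jc_1\le c_0/4$.
\end{proof}

\subsection{Proofs of Theorem \ref{main} and Corollary \ref{cor-flat}}
\begin{proof}[Proof of Theorem \ref{main}]
Write $\lambda=\lambda_k(\Omega)$. The one-dimensional Poincar\'e inequality gives $w\sqrt\lambda\ge\pi$.
We may require $C_n\ge3$ and $c_n\le1$. If $\ell\sqrt\lambda<1$, the right side of \eqref{main-ineq} then exceeds $eL_n|\Omega|\lambda^{n/2}$,
and the Berezin--Li--Yau bound applies.

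Assume now that $\ell\sqrt\lambda\ge1$. Put $C_0=3\alpha_n^2$ and $\sigma=\sqrt\lambda+C_0/\ell$. The dilate $\sigma\Omega$ has horizontal scale $\sigma\ell\ge1$,
lies in a slab of height $\sigma w\ge1$, and satisfies
\begin{equation}\label{dilate}
\lambda_k(\sigma\Omega)=\frac{\lambda}{\sigma^2}<\frac{\sqrt\lambda}{\sigma}=1-\frac{C_0}{\sigma\ell}.
\end{equation}
By Lemma \ref{lem-loss}, Proposition \ref{prop-count} applies to $\sigma\Omega$ with $\delta=C_0/(\sigma\ell)$.
By \eqref{shift}, Lemma \ref{lem-gain} applies with $\ell_1=\sigma\ell/(2n)$. Together they give
$$k\le L_n|\Omega|\Big(\sigma^n+\frac{C\sigma^{n-1}}{\ell}-\frac{c\,\sigma^{n-1}}{w}\Big).$$
Finally, $\sqrt\lambda\le\sigma\le(1+C_0)\sqrt\lambda$ and $\sigma^n\le\lambda^{n/2}+C\lambda^{(n-1)/2}/\ell$. This proves \eqref{main-ineq}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor-flat}]
We first show that $\ell_0=\ell_0(\Omega)$ satisfies
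\begin{equation}\label{iso}
|\Omega+B_r|\le(1+r/\ell_0)^n|\Omega|,\qquad r>0.
\end{equation}
Let $f(r)=|\Omega+B_r|-|\Omega|$ and $r_0=\mathrm{width}(\Omega)/2$. By \eqref{clip}, $f(r)\le|\Omega|r/\ell_0$ for $r\le r_0$.
Every point of $\Omega$ is within $r_0$ of $\partial\Omega$, so \eqref{clip} also gives $\ell_0\le r_0$.
Kneser's inequality \cite{Kneser} states that $f(tb)-f(ta)\le t^n(f(b)-f(a))$ for $0<a\le b$ and $t\ge1$.
Letting $a\to0$, we get $f(r)\le(r/r_0)^nf(r_0)\le|\Omega|(r/\ell_0)^n$ for $r>r_0$. This proves \eqref{iso}.

Applying an orthogonal map to $A\Omega$, we may assume that
\begin{equation}\label{svd}
A=\mathrm{diag}(s_1,\dots,s_n)\,O,\qquad O\text{ orthogonal}.
\end{equation}
Then $A^{-1}B_r'\subset B_{r/s_{n-1}}$, so by \eqref{iso} the number $s_{n-1}\ell_0$ is a horizontal scale for $A\Omega$.
Also $A\Omega$ lies in a horizontal slab of height $s_n\diam(\Omega)$. The corollary follows from Theorem \ref{main}.
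\end{proof}

\section{P\'olya's conjecture on linear images}
If two or more directions are short, the loss in Lemma \ref{lem-loss} is of the same order as the gain. We reduce it by using the tangent planes of the boundary.

\subsection{The loss at an almost flat boundary}
For a half-space there is no loss, by the Wiener--Hopf factorization of $p$. The next lemma is a local form of this fact.

\begin{lem}\label{lem-multiplier}
For each $N\in\cn$ and each unit vector $e\in\rr^m$ there is a multiplier $F_e$ such that
\begin{itemize}
\item[(i)] its convolution kernel is supported in $\{h:h\cdot e\le0,\ |h|\le2^{5N}\}$;
\item[(ii)] $\|g-F_eg^3\|_{L^2}^2\le C2^{-6N}$;
\item[(iii)] $F_e\mu$ is uniformly continuous, and $|F_e|\mu\le1+C/N$.
\end{itemize}
\end{lem}

\begin{proof}
Write $\eta=te+\eta''$ with $\eta''\perp e$. For $|\eta''|\ge1$ put $F(\eta)=0$. For $|\eta''|<1$ put
$$F(\eta)=\int_0^\infty J_0\big(u\sqrt{1-|\eta''|^2}\big)e^{iut}\,du
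=\begin{cases}p^{-1/2},&p>0,\\ i\,\mathrm{sgn}(t)\,|p|^{-1/2},&p<0.\end{cases}$$
This is the classical Fourier transform of the Bessel function $J_0$ on a half-line. Thus the kernel of $F$ is a tempered distribution supported in $\{h\cdot e\le0\}$.

Fix a Schwartz function $\psi\ge0$ with integral $1$ whose Fourier transform is supported in the unit ball. Put $\psi_r(\zeta)=r^m\psi(r\zeta)$, and define
$$F_e=\frac1N\sum_{4N<j\le5N}F*\psi_{2^j}.$$
Convolving a symbol with $\psi_r$ multiplies its kernel by a smooth function supported in $\{|h|\le r\}$. This gives (i).

Let $r\ge1$ and $d=||\eta|-1|$, so that $|p|=d(1+|\eta|)$. The integral of $|p|^{-1/2}$ over any ball of radius $u$ is at most $Cu^{m-1/2}$. Therefore
$$\int_{|\zeta|\ge u}|p(\eta-\zeta)|^{-1/2}\psi_r(\zeta)\,d\zeta\le Cr^{1/2}(1+ru)^{-3},\qquad u\ge0.$$
For $|\zeta|\le d/2$ we have $(p(\eta)/p(\eta-\zeta))^{1/2}=1+O(|\zeta|/d)$. Taking $u=0$ if $rd\le1$ and $u=d/2$ otherwise, we obtain
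\begin{align*}
|p|^{1/2}|F*\psi_r|&\le1+C\min\{(rd)^{1/2},(rd)^{-1}\}&&\text{on }\rr^m,\\
|1-p^{1/2}F*\psi_r|&\le C\min\{1,(rd)^{-1}\}&&\text{for }|\eta|<1.
\end{align*}
The second bound gives $\|g-(F*\psi_r)g^3\|_{L^2}^2\le Cr^{-3/2}$, and hence (ii).
The minimum in the first bound has a bounded sum over dyadic $r$, which gives the inequality in (iii).
The same estimates with $|\nabla\psi_r|$ in place of $\psi_r$ show that $|F_e|+|\nabla F_e|\le C_N(1+|\eta|)^{-1}$. So $F_e\mu$ is uniformly continuous.
\end{proof}

\begin{lem}\label{lem-flat}
Let $\Omega$ be a bounded Lipschitz domain and $0<\theta<1$. There is $s_0=s_0(\Omega,\theta)$ with the following property.
If $s=s_n(A)\ge s_0$, then $(\theta,1+\theta)$ is a leakage bound for $G=A\Omega$ with the horizontal scale $\ell=s\ell_0(\Omega)$.
\end{lem}

\begin{proof}
Since $\|A^{-1}\|=1/s$, \eqref{iso} shows that $\ell$ is a horizontal scale. In this proof $\chi_x$ and $d_x$ refer to $G$.
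Take $R_x$ and $E$ from Lemma \ref{lem-loss} with $\varepsilon=\theta/4$. We choose a large $N$, then a small $\varepsilon_1>0$, both depending only on $\Omega$ and $\theta$,
as specified at the end. Put
$$r=2^{5N},\qquad \mathcal L=\{(y,x)\notin G:d_x(y)<r\}.$$
Fix a finite $(\varepsilon_1/r)$-dense subset $\mathcal E$ of the unit sphere of $\rr^m$. By Lemma \ref{lem-multiplier}(iii) there is $r'$ such that the multipliers
$T_e=(F_e\mu)*\psi_{r'}$ satisfy
\begin{equation}\label{Te}
\sum_{e\in\mathcal E}\sup|T_e-F_e\mu|\le\theta/4,\qquad |T_e|\le1+C/N.
\end{equation}
Their kernels are supported in $\{|h|\le r'\}$.

{\bf Step 1. A decomposition of the layer.}
We claim that for large $s$ there are measurable sets $P_e\subset\mathcal L$, $e\in\mathcal E$, at mutual distance greater than $2r'$, such that
\begin{itemize}
\item[(a)] if $(y,x)\in P_e$, $|h|\le r$ and $h\cdot e\ge0$, then $(y+h,x)\notin G$;
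\item[(b)] the set $P_0=\mathcal L\setminus\bigcup_eP_e$ has measure at most $C_\Omega\,\varepsilon_1|G|/\ell$.
\end{itemize}
The set $\mathcal L'=A^{-1}\mathcal L$ lies outside $\Omega$ and within $r/s$ of $\partial\Omega$, so $|\mathcal L'|\le C_\Omega r/s$.
Take a grid of cubes of side $b/s$, where $b\ge r$ is large and independent of $s$. By averaging over translates of the grid, we can arrange that the points of $\mathcal L'$
within $2r'/s$ of the faces have measure at most $4n(r'/b)|\mathcal L'|\le\varepsilon_1/s$. Discard these points.

At most $C_\Omega(s/b)^{n-1}$ cubes meet $\mathcal L'$. Call such a cube $Q$ flat if, for some unit vector $\nu$ and some $t\in\rr$,
$$3Q\cap\{z\cdot\nu<t-\varepsilon_1/s\}\subset3Q\cap\Omega\subset\{z\cdot\nu<t+\varepsilon_1/s\}.$$
Let $X_s$ be the set of $z_0\in\partial\Omega$ for which these inclusions, with the ball $B(z_0,5\sqrt n\,b/s)$ in place of $3Q$, hold for no $\nu$ and $t$.
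By Rademacher's theorem $\partial\Omega$ has a tangent plane almost everywhere, so the surface measure of $X_s$ tends to $0$ as $s\to\infty$.
If $Q$ meets $\mathcal L'$ and is not flat, then $5Q\cap\partial\Omega$ is contained in $X_s$ and has surface measure at least $c_\Omega(b/s)^{n-1}$.
Hence there are $o(s^{n-1})$ such cubes, and their total volume is $o(1/s)$. Discard them.

In each flat cube, discard the points of $\mathcal L'$ with $z\cdot\nu<t+3\varepsilon_1/s$. They lie in a slab of thickness $4\varepsilon_1/s$,
so their total measure is at most $C_\Omega\varepsilon_1/s$. Let $\nu'$ be the horizontal component of $(A^{-1})^T\nu$, so that $|\nu'|\le1/s$.
Choose $e\in\mathcal E$ within $\varepsilon_1/r$ of $\nu'/|\nu'|$, or arbitrarily if $\nu'=0$. For horizontal $h$ as in (a),
$$A^{-1}h\cdot\nu=h\cdot\nu'\ge-\varepsilon_1/s,\qquad |A^{-1}h|\le b/s.$$
So $z+A^{-1}h\notin\Omega$ for each remaining $z\in Q\cap\mathcal L'$. We assign the images $Az$ of these points to $P_e$.
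Images coming from different cubes are at least $4r'$ apart. This proves the claim.

{\bf Step 2. The leakage bound.}
We use the same letters for the sections of $P_e$ and $P_0$ at height $x$. Let $v\in C_c^\infty(G_x)$.
By (a) and Lemma \ref{lem-multiplier}(i), $F_e\,pv$ vanishes on $P_e$. Therefore
$$\kappa v=(g-F_eg^3)\,gv+(F_e\mu)\,\mu v\qquad\text{on }P_e.$$
On $P_0$ we write $\kappa v=g\,gv$, and on $\{d_x\ge r\}$ we use Lemma \ref{lem-loss}. Thus we set
$$R_x'=1_{\{d_x\ge r\}}R_x+1_{P_0}\,g+\sum_{e\in\mathcal E}1_{P_e}(g-F_eg^3).$$
The $r'$-neighborhoods of the sets $P_e$ are disjoint, so $\|\sum_e1_{P_e}T_e\|\le1+C/N$. With \eqref{Te} and \eqref{loss1} this gives
$$\|(1-\chi_x)\kappa v-R_x'gv\|\le(1+C/N+\theta/2)\|\mu v\|+\theta\ell^{-1/2}\|v\|.$$
For $\ell\ge r$, \eqref{layer} gives $|\mathcal L|\le C2^{5N}|G|/\ell$. By \eqref{loss2}, (b) and Lemma \ref{lem-multiplier}(ii),
$$\int\|R_x'\|_2^2\,dx\le\big(E(2^{5N})+C_\Omega\varepsilon_1+C2^{-N}\big)|G|/\ell.$$
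It remains to choose $N$ with $C/N\le\theta/2$ and $E(2^{5N})+C2^{-N}\le\theta^2/2$, and $\varepsilon_1$ with $C_\Omega\varepsilon_1\le\theta^2/2$.
\end{proof}

\subsection{Proof of Theorem \ref{thm-affine}}
We need Melas's inequality \cite{Melas}. For a bounded domain $\Sigma\subset\rr^N$, $N\ge2$, it states that
$$\sum_{j=1}^k\lambda_j(\Sigma)\ge\frac{N}{N+2}\,\frac{k^{1+2/N}}{(L_N|\Sigma|)^{2/N}}+M_N\frac{|\Sigma|}{I(\Sigma)}\,k,$$
where $M_N>0$ and $I(\Sigma)=\min_a\int_\Sigma|z-a|^2dz$. If $\Sigma$ lies in a ball of radius $\varrho$, the numbers $\lambda_j(\Sigma)-M_N\varrho^{-2}$ therefore
satisfy the Li--Yau inequality. The Legendre transform and the Aizenman--Lieb integration \cite{AL} then give, for $\gamma\ge1$,
\begin{equation}\label{melas}
\sum_j(1-\lambda_j(\Sigma))_+^\gamma\le\frac{|\Sigma|}{(2\pi)^N}\int_{\rr^N}(1-M_N\varrho^{-2}-|\zeta|^2)_+^\gamma\,d\zeta.
\end{equation}
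This extends to open sets with finitely many components, by joining the components with thin tubes.

\begin{proof}[Proof of Theorem \ref{thm-affine}]
Suppose the theorem fails. After scaling, there is a sequence of matrices $A$ of the form \eqref{svd} and of indices $k$ such that, with $G=A\Omega$,
\begin{equation}\label{contra}
s_2/s_n\to\infty,\qquad \lambda_k(G)=1,\qquad k>L_n|G|.
\end{equation}
By the Poincar\'e inequality, $s_n\diam(\Omega)\ge\pi$. Passing to a subsequence, we may assume that $O$ converges, that $s_1,\dots,s_d\to\infty$, and that
$s_{d+1},\dots,s_n$ have finite positive limits. Here $2\le d\le n$, and Corollary \ref{cor-flat} excludes $d=n-1$.

{\bf Case 1: $d=n$.}
Put $\ell=s_n\ell_0$, $w=s_n\diam(\Omega)$ and $\ell_1=s_1\ell_0/(2n)$. By \eqref{iso} and the argument for \eqref{shift}, these numbers are admissible in Lemma \ref{lem-gain}
for a translate of $G$. Since $w\to\infty$ and $\ell_1/w\to\infty$, there is $c'=c'(\Omega)>0$ such that eventually
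\begin{equation}\label{gain-G}
\frac1{2\pi}\|U_G(2w)-I\|_1\ge c'|G|/\ell.
\end{equation}
Fix $0<\theta<1/4$. By Lemmas \ref{lem-flat} and \ref{lem-loss}, both $(\theta,1+\theta)$ and $(\alpha_n,1/2)$ are eventually leakage bounds.
Combining them with weights $1-4\theta$ and $4\theta$, we see that $(5\alpha_n\theta,1-\theta)$ is a leakage bound.
So we may take $\delta=C_1\theta/\ell$ in Proposition \ref{prop-count}, where $C_1=50\alpha_n^2$.

All this remains true for $\sigma G$, with $\ell$ and $w$ multiplied by $\sigma$, where $\sigma=1+C_1\theta/\ell$.
As in \eqref{dilate}, $\lambda_k(\sigma G)<1-C_1\theta/(\sigma\ell)$. Hence
$$k\le\sigma^n|G|\Big(L_n+\frac{C_1\theta-c'}{\sigma\ell}\Big)\le|G|\Big(L_n+\frac{C\theta-c'}{\ell}\Big).$$
For small $\theta$ this contradicts \eqref{contra}.

{\bf Case 2: $2\le d\le n-2$.}
Write $A=SB$ with $S=\mathrm{diag}(s_1,\dots,s_d,1,\dots,1)$. Then $B$ converges to an invertible matrix $B_\infty$. Let $\varepsilon>0$.
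Choose an open set $\mathcal O\supset\overline{B_\infty\Omega}$ that is the interior of a finite union of closed cubes of a fine grid, with $|\mathcal O|\le(1+\varepsilon)|B_\infty\Omega|$.
We may keep $\mathcal O$ inside a ball whose radius $\varrho$ does not depend on $\varepsilon$. Eventually $G\subset S\mathcal O$.

Over each open grid cube $Q\subset\rr^d$, the set $\mathcal O$ is a product $Q\times\Sigma_Q$ with $\Sigma_Q\subset\rr^{n-d}$.
Let $\mathcal N_{SQ}(t)$ be the number of Neumann eigenvalues not exceeding $t$ of the box $\mathrm{diag}(s_1,\dots,s_d)Q$.
Neumann bracketing in the first $d$ variables gives
$$k\le\sum_Q\sum_j\mathcal N_{SQ}\big(1-\lambda_j(\Sigma_Q)\big).$$
Only a fixed finite set of terms can be nonzero. All sides of the boxes tend to infinity, so lattice point counting gives $\mathcal N_{SQ}(t)/\det S\to L_d|Q|t_+^{d/2}$.
Applying \eqref{melas} with $N=n-d$ and $\gamma=d/2\ge1$, we find
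$$\limsup\frac{k}{\det S}\le L_d\sum_Q|Q|\sum_j(1-\lambda_j(\Sigma_Q))_+^{d/2}\le L_n|\mathcal O|\,(1-M_{n-d}\varrho^{-2})_+^{n/2}.$$
For small $\varepsilon$ the right side is less than $L_n|B_\infty\Omega|=\lim L_n|G|/\det S$. This again contradicts \eqref{contra}.
\end{proof}

\end{document}
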